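\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Haus}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\spt}{spt}

\title[Non-locality of removability in space]
{Non-locality of removability for quasiconformal embeddings in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge3$ we construct a continuum in $\R^n$ of finite $(n-1)$-dimensional Hausdorff measure that is not removable for quasiconformal embeddings of its complement, although all of its proper compact subsets are. The embedding that fails to extend can have dilatation arbitrarily close to one. Hence, already in $\R^3$ and for sets of finite area, removability is not local and the union of two removable sets need not be removable. In particular, neither the Ahlfors--Beurling condition nor any other local condition characterizes the removable sets in space.
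\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the class of compact subsets of $\R^n$ across which every quasiconformal embedding extends. A topological embedding $f\colon U\to\R^n$ of an open set $U\subset\R^n$ is $K$-quasiconformal if $f\in W^{1,n}_{\loc}(U)$ and $|Df|^n\le KJ_f$ almost everywhere. A compact set $E\subset\R^n$ is removable for quasiconformal embeddings, or briefly \emph{removable}, if every quasiconformal embedding $\R^n\setminus E\to\R^n$ is the restriction of a quasiconformal homeomorphism of the sphere $\R^n\cup\{\infty\}$. No continuity across $E$ is assumed.

The planar removable sets were identified by Ahlfors and Beurling \cite{AB}. They are the sets that are negligible for extremal distances (NED), meaning that the modulus of the curves joining two continua does not decrease when the curves are required to avoid $E$. In every dimension the compact NED sets are exactly those for which $W^{1,n}(\R^n\setminus E)=W^{1,n}(\R^n)$ with equal norms \cite{VG}. This is a local condition, and it is preserved under finite unions, see \cite[Theorem 1.2]{N1}.

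For $n\ge 3$, V\"ais\"al\"a \cite{V62} showed that compact sets with $\Haus^{n-1}(E)=0$ are NED. Aseev and Sychev \cite{AS} and Vodop'yanov and Gol'dshtein \cite{VG} proved that NED sets are removable. The converse is recorded as open in \cite[Section 1.2]{N1}. There is a parallel theory in which the map is assumed in advance to be a homeomorphism of the whole space. For that weaker notion, sets of $\sigma$-finite $\Haus^{n-1}$-measure are removable \cite{G}, and non-removable sets in space were constructed in \cite{B98,NW}. Bishop \cite{B94} asked whether the weaker notion is local, and Jones and Smirnov \cite{JS} whether it is preserved under unions. In the plane, Ntalampekos \cite{N2} has recently deduced affirmative answers to both questions from a theorem announced in \cite{OAI}. For embeddings in space, both properties would follow from the missing half of the Ahlfors--Beurling theorem. This leads to the following.

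\begin{problem}\label{problem}
Let $n\ge3$. Is every removable compact set in $\R^n$ an NED set? If not, is removability at least local and preserved under finite unions, as it is in the plane?
\end{problem}

We show that all of these statements are false. A set can be non-removable as a whole and become removable as soon as any relatively open piece of it is deleted.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $K>1$. There is a continuum $E\subset\R^n$ with $\Haus^{n-1}(E)<\infty$ that has the following properties.
\begin{enumerate}
\item[(i)] There is a smooth $K$-quasiconformal embedding $f\colon\R^n\setminus E\to\R^n$ whose image omits a ball. In particular, $E$ is not removable.
\item[(ii)] Every compact set $E'\subsetneq E$ is removable. Moreover, $U\setminus E$ is connected for every domain $U\subset\R^n$.
\end{enumerate}
\end{theorem}

The theorem is sharp in three respects. It fails for $n=2$ by \cite{AB}. The measure $\Haus^{n-1}(E)$ cannot be zero by \cite{V62,AS}. Finally, $K$ cannot equal $1$, by Liouville's theorem.

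\begin{corollary}\label{cor:main}
For every $n\ge3$ there are removable compact sets $E_1,E_2\subset\R^n$ of finite $\Haus^{n-1}$-measure such that
\begin{enumerate}
\item[(a)] $E_1\cup E_2$ is not removable,
\item[(b)] for some ball $U$, some quasiconformal embedding of $U\setminus E_1$ has no quasiconformal extension to $U$, and
\item[(c)] $E_1$ is not NED.
\end{enumerate}
\end{corollary}

Since our sets have finite $\Haus^{n-1}$-measure, they are all removable for homeomorphisms. Thus we do not answer the spatial versions of the questions in \cite{B94,JS}. We also do not know whether $E_1$ and $E_2$ can be disjoint.

The set $E$ is a limit of walls. Each wall is crossed by many small solid hoops, and each hoop is linked with two $(n-2)$-spheres, one on either side of the wall. If the spheres bound discs in the domain of an embedding, the images remain linked, and this holds the two sides of the wall together. In our construction each disc lies in the complement of $E$ except for one small hole, and all the holes of one generation are moved into a single prescribed ball. Deleting the part of $E$ in that ball closes them all at once. As long as the holes are open, the hoops can be unlinked and carried away.

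Several ingredients have earlier sources. Linking was used as an obstruction in quasiconformal geometry by Freedman and Skora \cite{FS} and by Semmes \cite{S}. Bishop \cite{B98} used the flexibility of thin sheets to build non-removable sets in $\R^3$; we obtain this flexibility from the corrugations of Nash and Kuiper \cite{Nash,Kuiper}. The summation of the jumps across a wall is of the kind used by Koskela \cite{Kos} for porous subsets of a hyperplane, with linked hoops in place of openings in the wall. Section \ref{sec:construction} contains the construction of $E$ and $f$, and Section \ref{sec:removability} the proof of part (ii). In Section \ref{sec:consequences} we derive a more precise form of Corollary \ref{cor:main}.

\section{Proof of Theorem \ref{thm:main} (i)}\label{sec:construction}

Fix $n\ge3$ and $K>1$. The letter $C$ denotes constants that depend only on $n$. Smooth embeddings of open sets are assumed to have positive Jacobian, and we write $K_f=|Df|^n/J_f$. For $\rho\in\{1,\frac12,\frac14,\dots\}$, a \emph{$\rho$-cube} is a set $\rho(z+[0,1]^n)$ with $z\in\Z^n$. A \emph{$\rho$-face} is a closed face of a $\rho$-cube, of any dimension from $0$ to $n-1$. Distance in the maximum norm is denoted by $\dist_\infty$.

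We call a pair $(\Sigma,f)$ \emph{admissible} if for some $\rho$
\begin{itemize}
\item $\Sigma$ is a non-empty connected union of finitely many $\rho$-faces,
\item $f\colon\R^n\setminus\Sigma\to\R^n$ is smooth, injective, and equal to the identity outside a bounded set, and
\item for every $\rho$-cube $Q$, the map $f|_{\inter Q}$ extends to a smooth embedding $f_Q$ of a neighbourhood of $Q$ with $K_{f_Q}<K$.
\end{itemize}

We describe one step of the construction. Let $(\Sigma,f)$ be admissible, let $k$ be the number of $\rho$-faces contained in $\Sigma$, and let $0<\eps\le1$. Take a negative power $\delta$ of $2$, and put $\sigma=\delta^{4/3}$. We require $\delta$ to be so small that
\begin{equation}\label{eq:parameters}
100\sigma<\delta<\rho/100\qquad\text{and}\qquad k^2\delta^{1/3}\le\eps .
\end{equation}
Divide each $(n-1)$-dimensional $\rho$-face of $\Sigma$ into $(n-1)$-cubes of side $\delta$. Those that do not touch the boundary of the face are called \emph{cells}. There are at most $k\delta^{1-n}$ cells. For a cell $c$, let $Q_c$ be the axis-parallel $n$-cube of side $\delta$ with the same centre. The cubes $Q_c$ have disjoint interiors, and $Q_c$ is at distance at least $\delta$ from every $\rho$-face other than the one containing $c$.

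Consider the model sets
\begin{gather*}
\beta=\{y: y_1^2+y_n^2=25,\ y_2=\dots=y_{n-1}=0\},\\
H=\{y:\dist(y,\beta)\le1\},\qquad T=\{y:\dist(y,\beta)<2\},\\
D^\pm=\{y: y_1=0,\ |y\mp5e_n|\le3\},\qquad
A^\pm=\{y\in D^\pm:1<|y\mp5e_n|<2\},\\
I^\pm=\{\pm te_n:6\le t\le7\}.
\end{gather*}
The circle $\beta$ crosses each disc $D^\pm$ exactly once, the annulus $A^\pm$ equals $D^\pm\cap(T\setminus H)$, and $I^\pm$ is a radial segment across this annulus. For each cell $c$, fix a similarity of ratio $\sigma$ that takes $0$ to the centre of $c$ and $\{y_n=0\}$ to the hyperplane of $c$. The images of the model sets are denoted by $\beta_c$, $H_c$, and so on. Unions of such sets are always taken over all cells and both signs. Define
\[
V=\{x:\dist_\infty(x,\Sigma)<\sigma\}\cup\bigcup T_c,\qquad F=\R^n\setminus V,\qquad
\Omega=V\setminus\bigcup(H_c\cup D_c^\pm).
\]
Then $V$ is a bounded domain contained in
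\[
N=\{x:\dist_\infty(x,\Sigma)\le10\sigma\}.
\]

We first make a hole in each annulus and move the holes to a prescribed place.

\begin{lemma}\label{lemma:holes}
Let $W$ be an open set that meets $\Omega$. There are a diffeomorphism $\Phi$ of $\R^n$, equal to the identity near $F\cup\bigcup(H_c\cup I_c^\pm)$, and open $(n-1)$-balls $\Delta_c^\pm$ with closures in $A_c^\pm\setminus I_c^\pm$, such that $\Phi(\Delta_c^\pm)\subset W$ and the hypersurfaces
\[
P_c^\pm=\Phi\big(\overline{A_c^\pm}\setminus\Delta_c^\pm\big)
\]
satisfy $\Haus^{n-1}(P_c^\pm)\le C\sigma^{n-1}$. Moreover, the closed set
\[
Z=F\cup\bigcup(H_c\cup P_c^\pm)
\]
has connected complement, and
\begin{equation}\label{eq:discs}
\Phi(D_c^\pm)\subset Z\cup W .
\end{equation}
\end{lemma}

\begin{proof}
The set $V\setminus\bigcup D_c^\pm$ is connected, being the union of the connected set $\{\dist_\infty(\cdot,\Sigma)<\sigma\}$ and of half-tubes that meet this set. Since $n\ge3$, it stays connected when the circles $\beta_c$ are removed. Pushing radially outwards in each $T_c$ maps the remaining set homeomorphically onto $\Omega$. Hence $\Omega$ is a domain.

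For each annulus, choose a smooth arc that starts perpendicularly at a point of $A_c^\pm\setminus I_c^\pm$, then runs in $\Omega$, and ends in $W$. As $n\ge3$, the arcs can be taken pairwise disjoint. Give them disjoint tubular neighbourhoods with closures in $V\setminus\bigcup(H_c\cup I_c^\pm)$. In each we use coordinates $(z,t)\in B^{n-1}\times(-1,2)$ in which the arc is $\{0\}\times[0,1]$ and the union of the discs is $\{t=0\}$.

Take $\chi\in C_c^\infty(B^{n-1})$ with $0\le\chi\le1=\chi(0)$, and $\psi\in C_c^\infty((-1,2))$ with $\psi=1$ on $[0,1]$. Let $\Phi$ be the time-one map of the vector field $\chi(z/\eta)\psi(t)\partial_t$, where $\eta>0$ is small. It takes the initial point of each arc to its endpoint, and it replaces the disc $\{|z|<\eta,\ t=0\}$ by the graph $t=\chi(z/\eta)$. The measure of this graph is $O(\eta^{n-2})$. We fix $\eta$ so that it is at most $\sigma^{n-1}$, and let $\Delta_c^\pm$ be sufficiently small balls around the initial points.

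The complement of $Z$ is $\Phi(\Omega\cup\bigcup\Delta_c^\pm)$, which is connected because $\Delta_c^\pm\subset\overline\Omega$. The inclusion \eqref{eq:discs} follows from $D_c^\pm\setminus A_c^\pm\subset F\cup H_c$.
\end{proof}

The holes allow us to redefine $f$ so that it is smooth near $Z$, at a small cost in area.

\begin{lemma}\label{lemma:step}
Suppose that the image of $f$ omits a closed ball $O$, and let $O'$ be a smaller concentric closed ball. Then there is an admissible pair $(\Sigma',f')$ such that $\Sigma'\cap Z=\emptyset$, $f'=f$ on $F$, the image of $f'$ omits $O'$, and
\[
\Haus^{n-1}(\Sigma')\le\Haus^{n-1}(\Sigma)+C\eps .
\]
\end{lemma}

We postpone the proof and first construct the set and the map of the theorem. Let $\Sigma_0=\partial[0,1]^n$. Put $f_0(x)=x/2$ inside the unit cube and $f_0(x)=x$ outside it. Take concentric closed balls $O_j\subset(\frac12,1)^n$ whose radii decrease strictly to a positive limit. Let $W_0,W_1,\dots$ be a sequence in which every open ball with rational centre and radius occurs infinitely often.

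Suppose that $(\Sigma_j,f_j)$ is admissible and that $f_j$ omits $O_j$. Carry out the step above with $\eps=2^{-j}$, and attach the index $j$ to the resulting objects. If $j\ge1$, choose $\delta_j$ so small that also $N_j\cap Z_{j-1}=\emptyset$. In Lemma \ref{lemma:holes} take $W=W_j$ if $W_j$ meets $\Omega_j$, and $W=\R^n$ otherwise. Lemma \ref{lemma:step} then gives $(\Sigma_{j+1},f_{j+1})$, with $f_{j+1}$ omitting $O_{j+1}$.

Since $\overline{V_{j+1}}\subset\R^n\setminus Z_j\subset V_j$, the set
\[
E=\bigcap_{j}V_j=\bigcap_j\overline{V_j}
\]
is a continuum, and it is disjoint from every $Z_j$. The measures $\Haus^{n-1}(\Sigma_j)$ are bounded by $C$. Therefore $N_j$ can be covered by
\[
C\sigma_j^{1-n}\big(\Haus^{n-1}(\Sigma_j)+k_j\sigma_j\big)\le C\sigma_j^{1-n}
\]
cubes of side $\sigma_j$. It follows that $\Haus^{n-1}(E)<\infty$ and that the volume of $N_j$ tends to zero.

We have $\R^n\setminus E=\bigcup_jF_j$, $F_j\subset\inter F_{j+1}$, and $f_{j+1}=f_j$ on $F_j$. Setting $f=f_j$ on $F_j$ thus defines a smooth $K$-quasiconformal embedding of $\R^n\setminus E$. It is the identity outside a bounded set and omits the ball $\bigcap_jO_j$. Since $\R^n\setminus E$ is dense, $f$ is not the restriction of a homeomorphism of the sphere. This gives Theorem \ref{thm:main} (i).

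We turn to Lemma \ref{lemma:step}. We shall use twice the standard fact that a local diffeomorphism which is injective on a compact subset of the sphere is injective on a neighbourhood of that set. The next lemma shows that near a hypersurface there is no obstruction to making the dilatation small.

\begin{lemma}\label{lemma:corrugation}
Let $S\subset\R^n$ be a closed set with bounded complement, and let $P\subset\R^n$ be a smooth compact oriented hypersurface with boundary. Let $u$ be a smooth embedding of a neighbourhood of $S\cup P$ that is the identity outside a bounded set and satisfies $K_u<K$ on $S$. Then there is a smooth embedding $v$ of a neighbourhood of $S\cup P$ such that $K_v<K$, $v=u$ near $S$, and $\sup_P|v-u|$ is as small as we wish.
\end{lemma}

\begin{proof}
Enlarge $P$ slightly to a compact hypersurface $P_1$ in the domain of $u$ that contains $P$ in its interior. Let $\nu$ be its unit normal. Choose a smooth function $\chi$ on $P_1$, with support disjoint from $S$ and from $\partial P_1$, such that $\chi=1$ on the compact set $\{p\in P:K_u(p)\ge K\}$. Write $e$ for the Euclidean metric. For $p\in P_1$ define a quadratic form on $\R^n$ by
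\[
g_p=(u^*e)_p+\Lambda\chi(p)^2e .
\]
A linear map that induces a form with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ has dilatation $\prod_i(\lambda_1/\lambda_i)^{1/2}$. This number does not increase when a positive multiple of $e$ is added to the form, and it tends to $1$ as the multiple grows. We may therefore fix $\Lambda>0$ so that $g_p$ has dilatation less than $K$ for all $p\in P$.

We claim that there is a smooth embedding $w\colon P_1\to\R^n$, equal to $u$ outside $\spt\chi$, for which $w-u$ and $w^*e-g|_{TP_1}$ are uniformly as small as we wish. This is one stage of the Nash--Kuiper scheme \cite{Nash,Kuiper}; we recall the argument, using the corrugation in the form given in \cite{CDS}.

On $TP_1$ the form $\Lambda\chi^2e$ is a finite sum of terms $a^2d\ell^2$, where $a$ is smooth, $\spt a\subset\spt\chi$, and $d\ell\ne0$ on $\spt a$. Indeed, $e=\sum d\ell_i^2$ for any orthonormal coordinates $\ell_i$, locally these can be chosen with no axis normal to $P_1$, and we may use a partition of unity consisting of squares. By splitting each term into many equal parts, we make $|a\,d\ell|$ small with respect to $\frac12u^*e$. We add the terms one at a time, with errors so small that the induced metrics stay above $\frac12u^*e$.

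Let $w_0$ be the embedding obtained so far and $a^2d\ell^2$ the next term. Near $\spt a$, let $\xi$ be the tangent field that is $w_0^*e$-orthogonal to $\ker d\ell$ and has $d\ell(\xi)=1$. Put $\tau=dw_0(\xi)$, and let $\mu$ be a normal field along $w_0$ with $|\mu|=|\tau|$. Set $r=(1+a^2/|\tau|^2)^{1/2}$. Since $a/|\tau|$ is small, the equation
\[
\frac1{2\pi}\int_0^{2\pi}\cos(\theta\cos s)\,ds=\frac1r,
\]
whose left side is even in $\theta$ and equals $1-\theta^2/4+O(\theta^4)$, has a small solution $\theta$ that is a smooth odd function of $a/|\tau|$. The periodic function
\[
\gamma(p,s)=r\big(\cos(\theta\cos s)\,\tau+\sin(\theta\cos s)\,\mu\big)
\]
has mean $\tau(p)$ in $s$, and $|\gamma-\tau|\le|\tau|/4$. For large $\lambda$ define
\[
w_1(p)=w_0(p)+\frac1\lambda\int_0^{\lambda\ell(p)}\big(\gamma(p,s)-\tau(p)\big)\,ds .
\]
Then $w_1=w_0$ outside $\spt a$, $w_1=w_0+O(1/\lambda)$, and
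\[
dw_1=dw_0+\big(\gamma(\cdot,\lambda\ell)-\tau\big)\,d\ell+O(1/\lambda).
\]
As $\gamma$ is orthogonal to $dw_0(\ker d\ell)$ and $|\gamma|^2=|\tau|^2+a^2$, we obtain
\[
w_1^*e=w_0^*e+a^2d\ell^2+O(1/\lambda).
\]
Also, $w_1-w_0$ is $\frac13$-Lipschitz in the length metric of $w_0^*e$ for large $\lambda$. Hence $w_1$ separates pairs of points that are closer than a threshold independent of $\lambda$, and by uniform convergence it separates the other pairs for large $\lambda$. This proves the claim.

Let $g_p'$ be the form on $\R^n$ that equals $w^*e$ on $T_pP_1$ and satisfies $g_p'(\nu,\cdot)=g_p(\nu,\cdot)$. If the errors are small, then $g'$ is positive definite and has dilatation less than $K$ on $P$. Let $\Xi(p)$ be the unique linear map with positive determinant that extends $dw_p$ and induces $g_p'$. It is smooth in $p$ and equals $Du(p)$ outside $\spt\chi$. Near $P$ define
\[
v(p+t\nu)=u(p+t\nu)+w(p)-u(p)+t\big(\Xi(p)-Du(p)\big)\nu ,
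\]
and near $S$ put $v=u$. The definitions agree on small neighbourhoods because $\spt\chi\cap S=\emptyset$. On $P$ we have $v=w$ and $Dv=\Xi$. If $w$ is close enough to $u$, then $w(\spt\chi)\cap u(S)=\emptyset$, so $v$ is injective on $S\cup P$. It is therefore an embedding with $K_v<K$ on a neighbourhood of this set.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:step}]
Fix a concentric closed ball $O''$ strictly between $O'$ and $O$.

\emph{Step 1: moving the hoops.} The compact set $F\cup\{\infty\}$ has connected complement $V$ in the sphere. By Alexander duality, so does its homeomorphic image $f(F)\cup\{\infty\}$. Thus $\R^n\setminus f(F)$ is a domain, and it contains $O$. Let $u_1=f$ near $F$. Near each $H_c$ let $u_1$ be a sense-preserving similarity, chosen so that the sets $u_1(H_c)$ are pairwise disjoint and lie in $\inter O\setminus O''$. The set
\[
\R^n\setminus\Big(f(F)\cup O''\cup\bigcup u_1(H_c)\Big)
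\]
is again a domain. Apart from the endpoints, $u_1$ maps short end pieces of each segment $I_c^\pm$ into it. Since $n\ge3$, we can join these pieces within the domain so that the segments are mapped to pairwise disjoint smooth arcs.

Along each segment, complete the tangent vector of the image arc to a positive frame that agrees with the partial derivatives of $u_1$ near both ends. This is possible because $GL^+(n-1,\R)$ is connected. Extending linearly in the normal directions, and patching near the ends with a cut-off function, we obtain a local diffeomorphism near $F\cup\bigcup(H_c\cup I_c^\pm)$ that is injective on this set. After shrinking its domain, it is a smooth embedding, still denoted by $u_1$.

\emph{Step 2: making room in the target.} The compact set $Y=\bigcup u_1(\partial A_c^\pm\cup I_c^\pm)$, where $\partial A_c^\pm$ consists of two $(n-2)$-spheres, has zero $\Haus^{n-1}$-measure. So does the compact set
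\[
X=\bigcup_Q\big(Q\cap f_Q^{-1}(Y)\big),
\]
the union being over all $\rho$-cubes. Since $\Haus^{n-1}(\partial F)<\infty$, there is a finite union $R$ of small closed dyadic cubes with $X\subset\inter R$ and
\begin{equation}\label{eq:R}
\Haus^{n-1}(\partial R)+\Haus^{n-1}(\partial F\cap R)\le\eps .
\end{equation}
The set
\[
G=\R^n\setminus\Big(O''\cup\bigcup_Qf_Q(Q\setminus\inter R)\Big)
\]
is open. It contains $Y$ and $\inter O\setminus O''$, and hence also every $u_1(H_c)$. By its definition,
\begin{equation}\label{eq:room}
f(x)\notin G\qquad\text{for all }x\notin R\cup\Sigma .
\end{equation}

\emph{Step 3: embedding a neighbourhood of $Z$.} The set $A_c^\pm\setminus I_c^\pm$ is diffeomorphic to $\R^{n-1}$, and $\overline{A_c^\pm}\setminus u_1^{-1}(G)$ is a compact subset of it. Hence the flow of a compactly supported vector field on $A_c^\pm\setminus I_c^\pm$ expands the ball $\Delta_c^\pm$ until it covers this compact subset. Extending these fields to thin neighbourhoods of their supports, we get a diffeomorphism $\Theta$ of $\R^n$ that is the identity near $S:=F\cup\bigcup H_c$ and satisfies
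\[
\Theta\big(\overline{A_c^\pm}\setminus\Delta_c^\pm\big)\subset u_1^{-1}(G).
\]
Now $u=u_1\circ\Theta\circ\Phi^{-1}$ is a smooth embedding of a neighbourhood of $Z$. It equals $u_1$ near $S$ and maps $P:=\bigcup P_c^\pm$ into $G$. Lemma \ref{lemma:corrugation} gives a smooth embedding $v$ of a neighbourhood of $Z$ such that $K_v<K$, $v=f$ near $F$, and $v(P\cup\bigcup H_c)\subset G$.

\emph{Step 4: the new pair.} Let $\rho'<\rho$ be so small that $R$ is a union of $\rho'$-cubes. Let $M_1$ be the union of the $\rho'$-cubes that meet $F$, let $M_2$ be the union of those that meet $P\cup\bigcup H_c$, and put $M=M_1\cup M_2$. Then $Z\subset\inter M$. For small $\rho'$, the map $v$ is defined near $M$, it equals $f$ near $M_1$, and $v(M_2)\subset G$. Take a sense-preserving similarity $s$ with $s(R)\subset O''\setminus O'$. Define
\[
\Sigma''=\big((\Sigma\cup\partial R)\setminus\inter M\big)\cup\big(\partial M\cap(R\cup M_2)\big),
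\]
which is a finite union of $\rho'$-faces disjoint from $Z$. On $\R^n\setminus\Sigma''$ put
\[
f'=\begin{cases}
v&\text{on }M,\\
s&\text{on }R\setminus M,\\
f&\text{elsewhere.}
\end{cases}
\]

The map $f'$ is smooth. This is clear off $\partial M$, and near a point of $\partial M\setminus\Sigma''$ we have $f'=f$. It is also injective. Indeed, each of the three pieces is injective, and $s(R)$ is disjoint from $G$ and from the image of $f$. If $x\in M$ and $y\notin M\cup R\cup\Sigma$, then either $v(x)=f(x)$ or $v(x)\in G$, so $v(x)\ne f(y)$ by the injectivity of $f$ or by \eqref{eq:room}. Furthermore, $f'=f$ on $F$, and $f'$ omits $O'$. On the interior of each $\rho'$-cube, $f'$ is the restriction of $v$, of $s$, or of some $f_Q$.

To estimate the measure of $\Sigma''$, consider an $(n-1)$-dimensional $\rho'$-face in $\partial M\cap(R\cup M_2)$ that is not contained in $\partial R$. The cube of $M$ adjacent to it lies in $R$ or in $M_2$, and it meets both $Z$ and $\R^n\setminus Z$. Hence this cube meets
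\[
\Gamma=(\partial F\cap R)\cup P\cup\bigcup\partial H_c .
\]
By \eqref{eq:R}, Lemma \ref{lemma:holes} and \eqref{eq:parameters},
\[
\Haus^{n-1}(\Gamma)\le\eps+Ck(\sigma/\delta)^{n-1}\le C\eps .
\]
The set $\Gamma$ is a compact subset of a finite union of smooth hypersurfaces, so its Minkowski content equals $\Haus^{n-1}(\Gamma)$, see \cite[3.2.39]{Fed}. For small $\rho'$ it therefore meets at most $C\eps(\rho')^{1-n}$ of the $\rho'$-cubes. Together with \eqref{eq:R}, this gives $\Haus^{n-1}(\Sigma'')\le\Haus^{n-1}(\Sigma)+C\eps$.

Finally, $\R^n\setminus Z$ is a domain. By adding to $\Sigma''$ finitely many edges of a finer grid, we obtain a non-empty connected set $\Sigma'\subset\R^n\setminus Z$ of the same $\Haus^{n-1}$-measure. The pair formed by $\Sigma'$ and the restriction of $f'$ has all the required properties.
\end{proof}

\section{Proof of Theorem \ref{thm:main} (ii)}\label{sec:removability}

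We keep the notation of Section \ref{sec:construction}. For a cell $c$ of stage $j$, let $\Pi_c^\pm$ be the translate of $c$ by $10\sigma_j$ in the normal direction, towards the side of $D_c^\pm$. Let $L_c^\pm$ be the union of $\Pi_c^\pm$, the sphere $\partial D_c^\pm$, and the segment between them that corresponds to $\{\pm te_n:8\le t\le10\}$ in the model. The open $\sigma_j$-neighbourhood of $L_c^\pm$ lies in $F_j$, and that of $\beta_c$ lies in $H_c$. In particular, these neighbourhoods are contained in $2Q_c\setminus E$.

The argument rests on three lemmas, whose proofs are given at the end of the section.

\begin{lemma}\label{lemma:jumps}
Let $U\subset\R^n$ be open, and let $u\in W^{1,1}(U\setminus E)$ be bounded and continuous. Suppose that
\begin{equation}\label{eq:jumps}
\liminf_{j\to\infty}\ \delta_j^{n-1}\sum_c\diam u(\Pi_c^+\cup\Pi_c^-)=0,
\end{equation}
where the sum is over the cells of stage $j$ with $Q_c\subset U$. Then $u\in W^{1,1}(U)$.
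\end{lemma}

\begin{lemma}\label{lemma:linking}
Let $D$ be one of the discs $D_c^\pm$, and let $h$ be a topological embedding of a neighbourhood of $D\cup\beta_c$ into $\R^n$. Then
\[
\dist\big(h(\partial D),h(\beta_c)\big)\le\diam h(\partial D)+\diam h(\beta_c).
\]
\end{lemma}

\begin{lemma}\label{lemma:extension}
Let $U$ be a domain, and let $h\colon U\setminus E\to\R^n$ be a quasiconformal embedding that belongs to $W^{1,n}_{\loc}(U)$. Then $h$ extends to a quasiconformal embedding of $U$.
\end{lemma}

Let $E'\subsetneq E$ be compact, and let $h\colon\R^n\setminus E'\to\R^n$ be a quasiconformal embedding. Isolated boundary points are removable \cite[Theorem 17.3]{V71}, so $h$ extends to $\infty$ as an embedding into the sphere. After composing with a M\"obius transformation we may assume that $h(\infty)=\infty$. Fix an open ball $U$ that contains $E$ and the cubes $2Q_c$ of all stages. By injectivity, $h$ is bounded on $U\setminus E'$. The integral of $J_h$ over this set is therefore finite, and so
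\begin{equation}\label{eq:energy}
\|Dh\|_{L^n(U\setminus E)}<\infty .
\end{equation}

Choose a ball $W$ with rational centre and radius that meets $E$ but not $E'$. Let $j$ be one of the infinitely many indices with $W_j=W$. Since $E$ lies in the open set $V_j\setminus\bigcup H_c$, in which $\Omega_j$ is dense, the ball $W$ meets $\Omega_j$. Thus the holes of stage $j$ were placed in $W$, and by \eqref{eq:discs}
\[
\Phi_j(D_c^\pm\cup\beta_c)\subset Z_j\cup W\subset\R^n\setminus E'
\]
for every cell of this stage. The map $\Phi_j$ fixes $\partial D_c^\pm$ and $\beta_c$ pointwise. Lemma \ref{lemma:linking}, applied to $h\circ\Phi_j$, therefore gives
\begin{equation}\label{eq:across}
\diam h(\Pi_c^+\cup\Pi_c^-)\le3\big(\diam h(L_c^+)+\diam h(\beta_c)+\diam h(L_c^-)\big).
\end{equation}

For a ball $B(x,r)$ in the domain of $h$ we have the standard oscillation estimate
\[
\diam h(B(x,r/2))\le C\|Dh\|_{L^n(B(x,r))}.
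\]
It follows from the Sobolev embedding on the spheres $\partial B(x,t)$, $r/2<t<r$, and the openness of $h$. Any two points of $L_c^+$ are joined by a chain of at most $C\delta_j/\sigma_j=C\delta_j^{-1/3}$ balls of radius $\sigma_j/2$ centred on $L_c^+$. The same holds for $L_c^-$ and $\beta_c$. Hence \eqref{eq:across} yields
\[
\diam h(\Pi_c^+\cup\Pi_c^-)\le C\delta_j^{-1/3}\|Dh\|_{L^n(2Q_c\setminus E)}.
\]
The cubes $2Q_c$ of one stage have bounded overlap. By H\"older's inequality, the bound $1-\frac1n\ge\frac23$, and \eqref{eq:parameters},
\begin{align*}
\delta_j^{n-1}\sum_c\diam h(\Pi_c^+\cup\Pi_c^-)
&\le C\delta_j^{n-1}\delta_j^{-1/3}\big(k_j\delta_j^{1-n}\big)^{1-\frac1n}\|Dh\|_{L^n(U\setminus E)}\\
&\le Ck_j\delta_j^{1/3}\|Dh\|_{L^n(U\setminus E)}
\le C2^{-j}\|Dh\|_{L^n(U\setminus E)} .
\end{align*}
Thus the coordinates of $h$ satisfy \eqref{eq:jumps}. Lemma \ref{lemma:jumps} and \eqref{eq:energy} show that $h\in W^{1,n}_{\loc}(\R^n)$. By Lemma \ref{lemma:extension}, $h|_{\R^n\setminus E}$ extends to a quasiconformal embedding of $\R^n$, and hence to a quasiconformal homeomorphism of the sphere. By continuity the extension agrees with $h$ on $E\setminus E'$. So $E'$ is removable.

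Next let $U$ be any ball, and let $u$ be the characteristic function of a component of $U\setminus E$. For each cell, $\Pi_c^+$ and $\Pi_c^-$ are joined in $Q_c\setminus E$ by $\beta_c$ and the two segments corresponding to $\{\pm te_n:5\le t\le10\}$; here we use that $I_c^\pm\subset P_c^\pm$. So the sums in \eqref{eq:jumps} vanish. By Lemma \ref{lemma:jumps}, $u$ is a Sobolev function on $U$ with zero gradient, and hence $U\setminus E$ is connected. As $E$ is nowhere dense, the same follows for every domain. This completes the proof of Theorem \ref{thm:main} (ii), up to the three lemmas.

\begin{proof}[Proof of Lemma \ref{lemma:jumps}]
Let $\varphi\in C_c^\infty(U)$, and let $w=u\varphi$, extended by zero. Since $E$ has zero volume, it suffices to show that $\int_{\R^n\setminus E}\partial_iw=0$ for every $i$. Take $j$ so large that every $Q_c$ meeting $\spt\varphi$ lies in $U$, and omit the index $j$. We integrate $\partial_iw$ over $\R^n\setminus N$ along lines parallel to $e_i$. On almost every line, only the values of $w$ at the endpoints of the components of its intersection with $N$ contribute. There are at most $k$ such components.

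Call a line good if each of its $n-1$ constant coordinates is at distance more than $\delta$ from $\rho\Z$. The other lines that meet $N$ form a set of $(n-1)$-measure at most $Ck\delta$. They contribute at most $Ck^2\delta\|w\|_\infty$. On a good line, each component is a segment $[x-10\sigma e_i,x+10\sigma e_i]$, where $x$ lies in a cell $c$ perpendicular to $e_i$. Its contribution vanishes unless $Q_c\subset U$, and then it is at most
\[
\|\varphi\|_\infty\diam u(\Pi_c^+\cup\Pi_c^-)+20\sigma\|u\|_\infty\|\nabla\varphi\|_\infty .
\]
Using \eqref{eq:parameters} we obtain
\[
\Big|\int_{\R^n\setminus N_j}\partial_iw\Big|
\le\|\varphi\|_\infty\,\delta_j^{n-1}\sum_c\diam u(\Pi_c^+\cup\Pi_c^-)+C2^{-j}\|u\|_\infty\|\varphi\|_{C^1}.
\]
The volume of $N_j$ tends to zero, so the claim follows from \eqref{eq:jumps}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:linking}]
Consider $\Psi(x,y)=h(x)-h(y)$ on the compact oriented $n$-manifold $D\times\beta_c$. Its only zero is the interior point $(p,p)$, where $\{p\}=D\cap\beta_c$. Choose coordinates near $p$ in which $p=0$ and $D$ and $\beta_c$ are complementary linear subspaces. For small $x\in D$ and $y\in\beta_c$, the maps
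\[
\Psi_t(x,y)=h(x-ty)-h\big((1-t)y\big),\qquad0\le t\le1,
\]
vanish only at $x=y=0$. We have $\Psi_0=\Psi$, and $\Psi_1$ is injective. Hence the degree of $\Psi$ at $0$ is $\pm1$.

If the convex hulls of $h(\partial D)$ and $h(\beta_c)$ were disjoint, then $\Psi$ would map the boundary $\partial D\times\beta_c$ into a half-space not containing $0$, and the degree would be zero. So the convex hulls intersect, which implies the inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:extension}]
The distortion inequality for $h$ holds almost everywhere in $U$. By Reshetnyak's theorem \cite{R}, a non-constant map in $W^{1,n}_{\loc}(U)$ satisfying such an inequality has a continuous and open representative. It agrees with $h$ on $U\setminus E$, and we denote it also by $h$.

Suppose that $U_1,U_2\subset U$ are disjoint open sets with $h(U_1)\cap h(U_2)\ne\emptyset$. Since $E$ is nowhere dense, the open set $U_1'=(U_1\cap h^{-1}(h(U_2)))\setminus E$ is non-empty. For the same reason, $(U_2\cap h^{-1}(h(U_1')))\setminus E$ is non-empty. This contradicts the injectivity of $h$ on $U\setminus E$. Hence $h$ is injective on $U$.
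\end{proof}

\section{Unions, locality and NED sets}\label{sec:consequences}

The two parts of Theorem \ref{thm:main} together force the map $f$ to be singular at every point of $E$. As a result, every small portion of $E$ is removable without being locally removable.

\begin{proposition}\label{prop:portions}
Let $E$ and $f$ be as in Section \ref{sec:construction}, and let $U$ be an open ball that meets $E$ and whose closure does not contain $E$. Then $E\cap\overline U$ is removable but not NED, and $f|_{U\setminus E}$ has no quasiconformal extension to $U$.
\end{proposition}

\begin{proof}
Both $E\cap\overline U$ and $E\setminus U$ are removable by Theorem \ref{thm:main} (ii). Suppose that $f\in W^{1,n}_{\loc}(U)$. Then Lemma \ref{lemma:extension} extends $f$ to a quasiconformal embedding of the domain $\R^n\setminus(E\setminus U)$. This in turn extends to a homeomorphism of the sphere, contradicting Theorem \ref{thm:main} (i). Thus $f\notin W^{1,n}_{\loc}(U)$, and in particular $f$ has no quasiconformal extension to $U$.

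As in \eqref{eq:energy}, we have $f\in W^{1,n}(U\setminus E)$. If $E\cap\overline U$ were NED, it would be removable for $W^{1,n}$ by \cite{VG}. We would then have $\varphi f\in W^{1,n}(\R^n)$ for all $\varphi\in C_c^\infty(U)$, which we have just excluded.
\end{proof}

Corollary \ref{cor:main} follows by taking $E_1=E\cap\overline U$ and $E_2=E\setminus U$. A ball $U$ as in Proposition \ref{prop:portions} exists because $E$, being non-removable, has more than one point.

\end{document}
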